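\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Dom}{Dom}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sE}{\mathsf E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Spacing of gaps and the optimal norm bound]{Spacing of Spectral Gaps and the Optimal Norm Bound in the Subspace Perturbation Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let the spectrum of a (possibly unbounded) self-adjoint operator $A$ be split into two sets $\sigma$ and $\Sigma$ at distance $d>0$, which may interlace in any way. Denote by $D$ the infimum of the distances between the midpoints of the gaps that separate $\sigma$ from $\Sigma$; one always has $d\le D\le\infty$. We prove that under a self-adjoint perturbation $V$ with $\|V\|<d/2$ the spectral subspace associated with $\sigma$ rotates by a maximal angle
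$$
\theta\le\frac12\arcsin\left(\frac{\sin(\pi\|V\|/D)}{\sin(\pi d/(2D))}\right),
$$
and that equality occurs for all admissible values of $\|V\|$, $d$, and $D$. The bound is strictly decreasing in $D$. At $D=\infty$ it is the Davis--Kahan $\sin2\theta$ bound, and at $D=d$ it equals $\pi\|V\|/(2d)<\pi/4$. For finitely many separating gaps we obtain a strictly smaller bound. The proof uses a rational function of the perturbed operator, built from two auxiliary polynomials. As an example, we find the exact worst-case rotation for blocks of levels of the quantum harmonic oscillator.
\end{abstract}

\maketitle

\section{Introduction}

The subspace perturbation problem asks how far a spectral subspace of a self-adjoint operator can turn under a perturbation of given norm.

Let $A$ be a self-adjoint operator on a separable Hilbert space $\mathfrak H$, and let $\sigma$ and $\Sigma$ be non-empty sets such that
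\begin{equation}\label{sep}
\spec(A)=\sigma\cup\Sigma,\qquad \dist(\sigma,\Sigma)=d>0.
\end{equation}
Let $V$ be a bounded self-adjoint operator with
\begin{equation}\label{small}
\|V\|<d/2,
\end{equation}
and put $L=A+V$, $\Dom(L)=\Dom(A)$. Every point of $\spec(L)$ is within distance $\|V\|$ of $\spec(A)$. Hence $\omega=\spec(L)\cap\cO_{\|V\|}(\sigma)$, where $\cO_r$ denotes the closed $r$-neighborhood, is an isolated part of $\spec(L)$. The quantity to be estimated is
\begin{equation}\label{theta}
\theta=\arcsin\|P-Q\|,\qquad P=\sE_A(\sigma),\quad Q=\sE_L(\omega),
\end{equation}
where $\sE_A$ and $\sE_L$ are the spectral measures. Albeverio and Motovilov \cite{AM} formulate two questions, the first of which goes back to \cite{KMM}.
\begin{enumerate}
\item[(i)] \emph{Do \eqref{sep} and \eqref{small} force $\theta<\pi/2$?}
\item[(ii)] \emph{Which is the least function of $\|V\|/d$ that always bounds $\theta$?}
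\end{enumerate}

When the convex hull of one of the sets $\sigma$, $\Sigma$ does not meet the other, the $\sin2\Theta$ theorem of Davis and Kahan \cite{DK} gives the sharp bound $\theta\le\frac12\arcsin(2\|V\|/d)$. For arbitrary sets, $\theta<\pi/2$ was proved under the condition $\|V\|<c\,d$ with $c=0.3889\ldots$ by Kostrykin, Makarov, and Motovilov \cite{KMM}, with $c=0.4323\ldots$ by Makarov and Seelmann \cite{MS}, and with $c=0.4541\ldots$ in \cite[Theorem 5.4]{AM}. Seelmann \cite[Theorem 1]{S1} optimized the method of \cite{AM} and reached
$$
c=\frac12-\frac12\Bigl(1-\frac{\sqrt3}{\pi}\Bigr)^3=0.4548\ldots\,.
$$
His estimate is the strongest published one that we know of.

These results distinguish only two situations, the Davis--Kahan one and the generic one. Even a complete answer to (ii) would treat two sets that alternate in long bands exactly like two sets that alternate as often as \eqref{sep} permits. This suggests a finer question.
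\begin{enumerate}
\item[(iii)] \emph{What is the best bound on $\theta$ if the places where $\sigma$ and $\Sigma$ alternate are at least a distance $D$ apart?}
\end{enumerate}

In the present work we answer (iii). Call a gap of $\spec(A)$ \emph{separating} if one of its ends is in $\sigma$ and the other in $\Sigma$. Let $D$ be the infimum of the distances between the midpoints of different separating gaps (Definition \ref{Dsep} is slightly more flexible). This number is defined for every partition \eqref{sep} and lies in $[d,\infty]$, so no hypothesis is added. We prove that \eqref{sep} and \eqref{small} imply
\begin{equation}\label{main}
\theta\le M(\|V\|,d,D),
\end{equation}
where
\begin{equation}\label{M}
M(v,d,D)=\frac12\arcsin\left(\frac{\sin\frac{\pi v}{D}}{\sin\frac{\pi d}{2D}}\right),
\qquad M(v,d,\infty)=\frac12\arcsin\frac{2v}{d}.
\end{equation}
The bound is attained for every triple with $0\le 2v<d\le D\le\infty$. It decreases strictly in $D$, from $M(v,d,d)=\pi v/(2d)$ to the Davis--Kahan value. The endpoint $D=d$ thus answers (i) affirmatively and shows that the function sought in (ii) is $\pi x/2$. This universal bound is improved as soon as $D>d$. We also improve \eqref{main} itself whenever the number of separating gaps is finite and at least two.

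In \cite{AM,MS,S1} the perturbation is switched on in small steps, and the possible shrinking of the gaps is paid for at each step. Here we compare $A$ and $L$ directly, through a rational function with one pole in each separating gap.

The paper is organized as follows. Section \ref{Sprel} contains the definitions and three operator lemmas. In Section \ref{Spoly} we construct the coefficients of the rational function. Section \ref{Stan} gives a $\tan2\theta$ estimate that takes the positions of all separating gaps into account. The main result \eqref{main} and its optimality are proved in Section \ref{Smain} (Theorems \ref{Tmain} and \ref{Tsharp}). Section \ref{Sosc} deals with the harmonic oscillator.

Inner products are linear in the first argument. The identity operator is denoted by $I$ and is omitted in expressions like $A-\lambda$. We write $|T|=(T^*T)^{1/2}$. Inequalities between bounded self-adjoint operators refer to their quadratic forms.

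\section{Preliminaries}\label{Sprel}

We first fix the terminology.

\begin{definition}
The \emph{maximal angle} between the ranges of two orthogonal projections $P$ and $Q$ is $\arcsin\|P-Q\|$.
\end{definition}

Assume \eqref{sep}; then $\sigma$ and $\Sigma$ are closed. A separating gap is a bounded component of $\R\setminus\spec(A)$ with one end in $\sigma$ and one in $\Sigma$. There is such a gap between any $s\in\sigma$ and $t\in\Sigma$. Indeed, if, say, $s<t$, take $(a,b)$ with $b=\min(\Sigma\cap[s,t])$ and $a=\max(\sigma\cap[s,b])$. Separating gaps have length at least $d$, so we can number them from left to right by finitely or infinitely many consecutive integers.

\begin{definition}\label{Dsep}
A \emph{separating sequence} $\{\lambda_k\}$ is a choice, for each $k$, of a point $\lambda_k$ in the $k$-th separating gap such that $\dist(\lambda_k,\spec(A))\ge d/2$. Its \emph{step} is
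$$
D=\inf_k(\lambda_{k+1}-\lambda_k),
$$
with $D=\infty$ if there is only one separating gap.
\end{definition}

\begin{remark}\label{Ralt}
The midpoints of the separating gaps form a separating sequence. Any separating sequence has step $D\ge d$, since $(\lambda_k,\lambda_{k+1})$ meets $\spec(A)$. The points $\lambda_k$ cut $\R$ into intervals which alternately meet only $\sigma$ and only $\Sigma$.
\end{remark}

The first lemma is the standard monotonicity of the resolvent in a gap.

\begin{lemma}\label{Lres}
Let $A$ and $V$ be bounded self-adjoint operators, let $\lambda\in\R$, and suppose that $\|V\|\le v<\dist(\lambda,\spec(A))$. Put $u(t)=((t-\lambda)^2-v^2)^{-1}$. Then
$$
-v\,u(A)\le (A+V-\lambda)^{-1}-(A-\lambda)u(A)\le v\,u(A).
$$
\end{lemma}

\begin{proof}
For $0\le\tau\le1$ the operators $V_\tau=(1-\tau)V\pm\tau vI$ have norm at most $v$, so $R_\tau=(A+V_\tau-\lambda)^{-1}$ exists. Its derivative $-R_\tau(\pm v-V)R_\tau$ is non-positive for the upper sign and non-negative for the lower one. Therefore
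$$
(A-\lambda+v)^{-1}\le(A+V-\lambda)^{-1}\le(A-\lambda-v)^{-1}.
$$
It remains to use $(t-\lambda\mp v)^{-1}=(t-\lambda\pm v)u(t)$.
\end{proof}

Next we need a relative $\sin2\theta$ estimate for a single gap. Estimates of this type are familiar, and the idea of locating the spectrum of a product of two involutions comes from \cite{MoSe}; see also \cite{GKMV}.

\begin{lemma}\label{Lrel}
Let $G$ and $H$ be bounded self-adjoint operators, with $H$ boundedly invertible. Suppose that $-s|H|\le G-H\le s|H|$ for some $s\in[0,1)$. Then $P=\sE_H((0,\infty))$ and $Q=\sE_G((0,\infty))$ satisfy
$$
\arcsin\|P-Q\|\le\tfrac12\arcsin s.
$$
\end{lemma}

\begin{proof}
Put $J=2P-I$ and $K=2Q-I$, so that $JH=|H|$ and $KG=|G|$. By hypothesis, $G-H=|H|^{1/2}C|H|^{1/2}$ with $\|C\|\le s$. As $J$ is unitary and commutes with $|H|$, we get
\begin{equation}\label{rel}
\bigl|\langle Gx,Jx\rangle-\langle|H|x,x\rangle\bigr|
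=|\langle(G-H)x,Jx\rangle|\le s\langle|H|x,x\rangle,\qquad x\in\mathfrak H.
\end{equation}
Let $z$ belong to the spectrum of the unitary operator $KJ$. There are unit vectors $x_n$ with $KJx_n-zx_n\to0$, that is, $Jx_n-zKx_n\to0$. Then
$$
\langle Gx_n,Jx_n\rangle=\bar z\langle|G|x_n,x_n\rangle+o(1).
$$
Insert this into \eqref{rel}, divide by $\langle|H|x_n,x_n\rangle\ge\|H^{-1}\|^{-1}$, and pass to a subsequence. This gives $|\mu\bar z-1|\le s$ for some $\mu\ge0$. Since $s<1$, it follows that $\mu>0$ and $|\arg z|\le\arcsin s$. Hence
$$
2\|P-Q\|=\|J-K\|=\|KJ-I\|\le2\sin\bigl(\tfrac12\arcsin s\bigr),
$$
as claimed.
\end{proof}

The last lemma allows us to pass to limits.

\begin{lemma}\label{Llim}
Let $\dist(\sigma,\Sigma)>2v$. Let $L$ and $L_n$ be self-adjoint operators with spectra in $\cO_v(\sigma)\cup\cO_v(\Sigma)$. Suppose that $\Dom(L)\subset\Dom(L_n)$ and $L_nf\to Lf$ for all $f\in\Dom(L)$. Then, for every orthogonal projection $P$,
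$$
\|P-\sE_L(\cO_v(\sigma))\|\le\liminf_{n\to\infty}\|P-\sE_{L_n}(\cO_v(\sigma))\|.
$$
\end{lemma}

\begin{proof}
For non-real $z$ the operators
$$
(L_n-z)^{-1}-(L-z)^{-1}=(L_n-z)^{-1}(L-L_n)(L-z)^{-1}
$$
tend to zero strongly. Consequently $\chi(L_n)\to\chi(L)$ strongly for every bounded continuous function $\chi$ \cite[Theorem VIII.20]{RS}. Take $\chi=1$ on $\cO_v(\sigma)$ and $\chi=0$ on $\cO_v(\Sigma)$, and use the lower semicontinuity of the norm under strong convergence.
\end{proof}

\section{Two auxiliary polynomials}\label{Spoly}

In this section $v>0$, and $\lambda_1,\dots,\lambda_N$ are real numbers with $\lambda_{k+1}-\lambda_k>2v$. We set
\begin{equation}\label{uk}
I_k=(\lambda_k-v,\lambda_k+v),\qquad u_k(t)=\frac1{(t-\lambda_k)^2-v^2},
\end{equation}
and
$$
\Pi(t)=\prod_{k=1}^N\bigl((t-\lambda_k)^2-v^2\bigr),\qquad
\cE=\R\setminus\bigcup_{k=1}^N\overline{I_k}.
$$
The closed intervals $\overline{I_k}$ are disjoint. The function $u_k$ is negative on $I_k$ and positive outside $\overline{I_k}$. The polynomial $\Pi$ is negative on each $I_k$ and positive on $\cE$.

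\begin{lemma}\label{Lpq}
There exist real polynomials $p,q$ and real numbers $c,a_k,b_k$ such that
\begin{gather}
\frac{p^2}{\Pi}=c^2+\sum_{k=1}^Na_k^2u_k,\qquad
\frac{q^2}{\Pi}=1+\sum_{k=1}^Nb_k^2u_k,\label{squares}\\
\frac{p(t)q(t)}{\Pi(t)}=c+\sum_{k=1}^N\frac{a_kb_k}{v}\,(t-\lambda_k)u_k(t).\label{product}
\end{gather}
Moreover, $p>0$ on $\cE$, and $q(t)=\prod_{k=1}^N(t-\zeta_k)$ with $\zeta_k\in I_k$.
\end{lemma}

\begin{proof}
The polynomial $\Pi_k=\Pi u_k$ is positive on $\overline{I_k}$, and $\Pi'(\lambda_k\pm v)=\pm2v\,\Pi_k(\lambda_k\pm v)$. For a real polynomial $f$ of degree at most $N$, let $f_\infty$ be its coefficient of $t^N$, and put
$$
f_k^\pm=\frac{f(\lambda_k\pm v)}{\sqrt{\Pi_k(\lambda_k\pm v)}}.
$$
For two such polynomials $f$ and $g$, the partial fraction expansion reads
\begin{equation}\label{pf}
\frac{f(t)g(t)}{\Pi(t)}=f_\infty g_\infty+\frac1{2v}\sum_{k=1}^N
\left(\frac{f_k^+g_k^+}{t-\lambda_k-v}-\frac{f_k^-g_k^-}{t-\lambda_k+v}\right).
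\end{equation}
These polynomials form a space of dimension $N+1$. Hence it contains non-zero elements $p$ and $q$ with
$$
p_k^+=p_k^-,\qquad q_k^+=-q_k^-,\qquad k=1,\dots,N.
$$
Let $f$ be either $p$ or $q$. By \eqref{pf},
\begin{equation}\label{fsq}
\frac{f^2}{\Pi}=f_\infty^2+\sum_{k=1}^N(f_k^+)^2u_k.
\end{equation}
Since $f\ne0$, the coefficients on the right are not all zero. Thus $f$ has no zeros in $\cE$. If some $f_k^+$ vanished, the right-hand side of \eqref{fsq} would be positive on $I_k$, where the left-hand side is non-positive. So $f$ does not vanish at the ends of the intervals $I_k$ either.

It follows that $p$ has the same sign at both ends of each $I_k$. Hence it has one sign on all of $\cE$, and we choose it positive. The polynomial $q$ has opposite signs at the ends of $I_k$, so it has a zero $\zeta_k\in I_k$ for each $k$. Therefore its degree is $N$, and we normalize it by $q_\infty=1$. With $c=p_\infty$, $a_k=p_k^+$, and $b_k=q_k^+$, the identities \eqref{squares} and \eqref{product} follow from \eqref{pf}.
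\end{proof}

We do not need to compute the numbers $a_k$ and $b_k$. The Cauchy--Schwarz inequality eliminates the former, and a maximum principle bounds the latter.

\begin{proposition}\label{Phg}
Let $\rho_1,\dots,\rho_N>0$ be such that $w=\sum_k\rho_ku_k$ satisfies $w\le-1$ on every $I_k$. Then there are real numbers $c,\gamma_1,\dots,\gamma_N$ for which the functions
\begin{equation}\label{hg}
h(t)=c+\sum_{k=1}^N\gamma_k(t-\lambda_k)u_k(t),\qquad
g(t)=v\sum_{k=1}^N|\gamma_k|u_k(t)
\end{equation}
satisfy, for all $t\in\cE$,
\begin{equation}\label{hgest}
h(t)\prod_{k=1}^N(t-\lambda_k)>0,\qquad g(t)^2\le\frac{w(t)}{1+w(t)}\,h(t)^2.
\end{equation}
\end{proposition}

\begin{proof}
In the notation of Lemma \ref{Lpq}, put $\gamma_k=a_kb_k/v$. Then $h=pq/\Pi$. This proves the first inequality, because $t-\zeta_k$ and $t-\lambda_k$ have the same sign on $\cE$.

Let $B=\sum_kb_k^2u_k$. All $u_k$ are positive on $\cE$, so there \eqref{squares} gives
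\begin{equation}\label{CS}
g^2=\Bigl(\sum_k|a_kb_k|u_k\Bigr)^2\le B\sum_ka_k^2u_k
\le B\,\frac{p^2}{\Pi}=\frac{B}{1+B}\,h^2.
\end{equation}
Let $\kappa=\max_kb_k^2/\rho_k$, the maximum being attained at $k=j$. We have $b_j^2=\kappa\rho_j$, while $b_k^2\le\kappa\rho_k$ and $u_k(\zeta_j)>0$ for $k\ne j$. Since $q(\zeta_j)=0$, it follows that
$$
-1=B(\zeta_j)\le\kappa\,w(\zeta_j)\le-\kappa.
$$
Thus $\kappa\le1$ and $0\le B\le w$ on $\cE$. Together with \eqref{CS}, this completes the proof.
\end{proof}

\section{An a priori generic $\tan2\theta$ estimate}\label{Stan}

We now turn Proposition \ref{Phg} into a rotation bound. The number of separating gaps may be infinite.

\begin{theorem}\label{Ttan}
Let $A$ be a (possibly unbounded) self-adjoint operator satisfying \eqref{sep}, and let $\{\lambda_k\}$ be a separating sequence. Let $V$ be self-adjoint with $\|V\|\le v$, where $0<v<d/2$. Define $I_k$ and $u_k$ by \eqref{uk}. Suppose that $\{\rho_k\}$ is a bounded sequence of positive numbers such that
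\begin{equation}\label{wcond}
w(t):=\sum_k\frac{\rho_k}{(t-\lambda_k)^2-v^2}\le-1\qquad\text{for all }t\in\bigcup_kI_k.
\end{equation}
Then the maximal angle \eqref{theta} satisfies $\theta<\pi/4$ and
\begin{equation}\label{tan}
\tan^22\theta\le\sup_{t\in\spec(A)}w(t).
\end{equation}
\end{theorem}

\begin{proof}
The points $\lambda_k$ are at least $d$ apart and at least $d/2$ away from $\spec(A)$. Hence the series converges, and the supremum $W$ in \eqref{tan} is finite and positive. Put $s=\sqrt{W/(1+W)}<1$. We must show that $\theta\le\frac12\arcsin s$.

Fix $t_0\in\sigma$ and $t_1\in\Sigma$, and let $n\ge\max\{|t_0|,|t_1|\}$. Put $S_n=\spec(A)\cap[-n,n]$ and $A_n=\varphi_n(A)$, where
$$
\varphi_n(t)=\begin{cases}t,&t\in S_n,\\ t_0,&t\in\sigma\setminus S_n,\\ t_1,&t\in\Sigma\setminus S_n.\end{cases}
$$
Then $\spec(A_n)\subset S_n$ and $\sE_{A_n}(\sigma)=P$. By dominated convergence, $A_nf\to Af$ for $f\in\Dom(A)$. Let $L_n=A_n+V$ and $Q_n=\sE_{L_n}(\cO_v(\sigma))$. Since $Q=\sE_L(\cO_v(\sigma))$, Lemma \ref{Llim} reduces the claim to
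\begin{equation}\label{goal}
\arcsin\|P-Q_n\|\le\tfrac12\arcsin s.
\end{equation}

From now on we keep only those $\lambda_k$ that lie in $[-n,n]$. They form a finite non-empty family. The discarded terms of $w$ are positive on the retained intervals $I_k$ and on $S_n$. So the truncated sum is still at most $-1$ on these intervals, and it is at most $W$ on $S_n$. Proposition \ref{Phg} provides numbers $c,\gamma_k$ such that the functions \eqref{hg} obey
\begin{equation}\label{gsh}
h\ne0\quad\text{and}\quad 0\le g\le s|h|\qquad\text{on }S_n.
\end{equation}
By \eqref{hgest} and Remark \ref{Ralt}, $h$ has one sign on $\sigma\cap S_n$ and the opposite sign on $\Sigma\cap S_n$. Changing the signs of $c$ and of all $\gamma_k$ if necessary, we may assume that $h>0$ on $\sigma\cap S_n$. Then $H=h(A_n)$ is boundedly invertible, because $S_n$ is compact, and $\sE_H((0,\infty))=P$.

Now let
$$
F(t)=c+\sum_k\frac{\gamma_k}{t-\lambda_k},\qquad G=F(L_n).
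$$
Apply Lemma \ref{Lres} at each $\lambda_k$, multiply by $\gamma_k$, and sum. The result is
\begin{equation}\label{encl}
-g(A_n)\le G-H\le g(A_n).
\end{equation}
By \eqref{gsh}, this implies $-s|H|\le G-H\le s|H|$.

The same computation for real numbers in place of $A_n$ and $V$ gives
$$
|F(t+\tau)-h(t)|\le g(t)<|h(t)|\qquad\text{for }t\in S_n,\ |\tau|\le v.
$$
Hence $F$ is positive on $\cO_v(\sigma\cap S_n)$ and negative on $\cO_v(\Sigma\cap S_n)$. These two sets cover $\spec(L_n)$, so $\sE_G((0,\infty))=Q_n$. Lemma \ref{Lrel} now yields \eqref{goal}.
\end{proof}

\section{The optimal rotation bound}\label{Smain}

We start with the dependence of the function \eqref{M} on the step.

\begin{proposition}\label{Pmon}
Let $0<v<d/2$. Then $M(v,d,D)$ is continuous and strictly decreasing in $D\in[d,\infty]$, and $M(v,d,d)=\pi v/(2d)$.
\end{proposition}

\begin{proof}
Put $\ell=\pi/D$, so that $0<\ell v<\ell d/2\le\pi/2$ for finite $D$. Since $x\cot x$ decreases strictly on $(0,\pi/2]$,
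$$
\ell\,\frac{\partial}{\partial\ell}\log\frac{\sin\ell v}{\sin(\ell d/2)}
=\ell v\cot\ell v-\frac{\ell d}2\cot\frac{\ell d}2>0.
$$
The quotient of sines equals $\sin(\pi v/d)$ at $\ell=\pi/d$ and tends to $2v/d$ as $\ell\to0$.
\end{proof}

The main result follows from Theorem \ref{Ttan} with equal weights.

\begin{theorem}\label{Tmain}
Let $A$ be a (possibly unbounded) self-adjoint operator satisfying \eqref{sep}, and let $D$ be the step of any separating sequence. Let $V$ be a bounded self-adjoint operator with $v:=\|V\|<d/2$. Then the maximal angle \eqref{theta} satisfies
\begin{equation}\label{mainT}
\theta\le M(v,d,D)\le\frac{\pi v}{2d}<\frac\pi4,
\end{equation}
with $M$ given by \eqref{M}. If the number $N$ of separating gaps is finite and $N\ge2$, then
\begin{equation}\label{finite}
\tan^22\theta\le\tan^2\bigl(2M(v,d,D)\bigr)-\frac{4v}{\pi D\,(N+2)}\tan\frac{\pi v}{D}.
\end{equation}
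\end{theorem}

\begin{proof}
We may assume that $v>0$. The second inequality in \eqref{mainT} follows from Proposition \ref{Pmon}.

If there is just one separating gap, the weight $\rho=v^2$ satisfies \eqref{wcond}. Then \eqref{tan} gives $\tan^22\theta\le v^2/(d^2/4-v^2)$, which means that $\theta\le M(v,d,\infty)$.

Let $D<\infty$. Put $\ell=\pi/D$ and take all weights $\rho_k$ equal to $\rho=(v/\ell)\tan\ell v$. We compare $w$ with the corresponding sum over the lattice $D\Z$. By the partial fraction expansion of the cotangent,
\begin{equation}\label{U}
\begin{split}
U(r):=\sum_{n\in\Z}\frac{\rho}{(r+nD)^2-v^2}
&=\frac{\rho\ell}{2v}\bigl(\cot\ell(r-v)-\cot\ell(r+v)\bigr)\\
&=\frac{\sin^2\ell v}{\sin^2\ell r-\sin^2\ell v}.
\end{split}
\end{equation}

First let $t=\lambda_k+r$ with $|r|<v$. For $n\ge1$ we have $|t-\lambda_{k\pm n}|\ge nD\mp r>v$ whenever $\lambda_{k\pm n}$ exists. The $k$-th term of $w(t)$ equals the term $n=0$ of $U(r)$, and all other terms of $U(r)$ are positive. Comparing term by term, we get $w(t)\le U(r)\le-1$. Thus \eqref{wcond} holds.

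Next let $t\in\spec(A)$. Let $x$ and $y$ be the distances from $t$ to the nearest $\lambda_k$ on the left and on the right; a distance is infinite if there is no such point. Then $x,y\ge d/2$ and $x+y\ge D$. The number $r=\min\{x,D-d/2\}$ therefore satisfies
$$
d/2\le r\le D-d/2,\qquad r\le x,\qquad D-r\le y.
$$
The successive points $\lambda_k$ to the left of $t$ are at distances at least $r+nD$ from it, $n=0,1,\dots$. Those to the right are at distances at least $D-r+nD$. Hence
\begin{equation}\label{wU}
w(t)\le U(r)\le U(d/2)=\tan^2\bigl(2M(v,d,D)\bigr).
\end{equation}
Theorem \ref{Ttan} now gives \eqref{mainT}.

Finally, suppose that $N_1$ of the points $\lambda_k$ lie to the left of $t$ and $N_2=N-N_1$ to the right. Since $0<r<D$, the terms of $U(r)$ left unused in \eqref{wU} add up to at least
$$
\frac{\rho}{D^2}\sum_{i=1}^2\sum_{n\ge N_i}\frac1{(n+1)^2}
\ge\frac{\rho}{D^2}\left(\frac1{N_1+1}+\frac1{N_2+1}\right)
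\ge\frac{4\rho}{D^2(N+2)}.
$$
Subtracting this from the right-hand side of \eqref{wU} gives \eqref{finite}.
\end{proof}

We next show that $M$ cannot be lowered at any point. The spectral sets in the example are two arithmetic progressions. Such sets also underlie McEachin's proof \cite{McE} that the constant $\pi/2$ in the bound for the Sylvester equation is sharp.

\begin{theorem}[Optimality of the function $M$]\label{Tsharp}
Let $0\le2v<d\le D\le\infty$. There are a self-adjoint operator $A$ satisfying \eqref{sep}, with a separating sequence of step $D$, and a self-adjoint operator $V$ with $\|V\|=v$, such that $\theta=M(v,d,D)$.
\end{theorem}

\begin{proof}
Let $\tau=(\tau_1,\tau_2,\tau_3)$ be the Pauli matrices. If the unit vectors $\mathbf n,\mathbf m\in\R^3$ make an angle $\phi$, then the difference of the projections $\frac12(I+\mathbf n\cdot\tau)$ and $\frac12(I+\mathbf m\cdot\tau)$ has norm $\frac12|\mathbf n-\mathbf m|=\sin(\phi/2)$. For $D=\infty$ it thus suffices to take $A=\sqrt{d^2/4-v^2}\,\tau_3-v\tau_1$, $V=v\tau_1$, and $\sigma=\{d/2\}$.

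Let $D<\infty$, and put $\ell=\pi/D$, $\alpha=\ell d/2$, and $\beta=\ell v$. Since $0\le\beta<\alpha\le\pi/2$, there is $\eta\in(0,\pi/2]$ with $\cos\alpha=\cos\beta\cos\eta$. Consider the unitary matrix
$$
S=e^{-i\beta\tau_1}e^{i\eta\tau_3}=\cos\alpha+i\sin\alpha\;\mathbf n\cdot\tau,
$$
where
$$
\mathbf n=\frac1{\sin\alpha}\,(-\sin\beta\cos\eta,\ -\sin\beta\sin\eta,\ \cos\beta\sin\eta).
$$
The unit vector $\mathbf n$ makes the angle $\arcsin(\sin\beta/\sin\alpha)=2M(v,d,D)$ with $(0,0,1)$.

In $L_2((0,\ell);\mathbb C^2)$ let $Af=-if'$ on the Sobolev functions with $f(\ell)=Sf(0)$. Let $V$ be multiplication by the constant matrix $v\tau_1$. Choose non-zero vectors $\xi_\pm$ with $(\mathbf n\cdot\tau)\xi_\pm=\pm\xi_\pm$, so that $S\xi_\pm=e^{\pm i\alpha}\xi_\pm$. The functions
$$
e^{i\lambda x}\xi_\pm,\qquad\lambda\in\pm d/2+2D\Z,
$$
form an orthogonal basis of eigenfunctions of $A$. Put $\sigma=d/2+2D\Z$ and $\Sigma=-d/2+2D\Z$. These sets are at distance $d$, and the midpoints of the separating gaps are $\lambda_k=kD$. The projection $P$ is multiplication by $\frac12(I+\mathbf n\cdot\tau)$.

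Similarly, let $\tau_3e_\pm=\pm e_\pm$, $e_\pm\ne0$. The functions
$$
e^{i\lambda x}e^{-ivx\tau_1}e_\pm,\qquad\lambda\in\pm\eta/\ell+2D\Z,
$$
satisfy the boundary condition and form an orthogonal basis of eigenfunctions of $L$. We have $0<\eta/\ell<D$, while $\cO_v(\sigma)\subset(0,D)+2D\Z$ and $\cO_v(\Sigma)\subset(-D,0)+2D\Z$. Hence $\omega=\eta/\ell+2D\Z$, and $Q$ is multiplication by the continuous matrix function
$$
\tfrac12\,e^{-ivx\tau_1}(I+\tau_3)\,e^{ivx\tau_1}.
$$
Evaluating at $x=0$ gives $\|P-Q\|\ge\sin M(v,d,D)$. The reverse inequality is Theorem \ref{Tmain}.
\end{proof}

\begin{remark}
One may add to this example a direct summand on which $V=0$. Therefore $M(v,d,D)$ is also the exact bound for the fixed periodic band sets $\sigma=[d/2,D-d/2]+2D\Z$ and $\Sigma=-\sigma$.
\end{remark}

\begin{remark}
By Proposition \ref{Pmon}, $D$ may be replaced in \eqref{mainT} by any number between $d$ and the step. If consecutive separating gaps are at distance at least $b$ from each other, one may use $d+b$. If the lengths of any two consecutive separating gaps add up to at least $d+d'$, where $d'\ge d$, one may use $(d+d')/2$.
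\end{remark}

\begin{remark}
The values at $x=v/d$ of the estimating functions in \cite[Theorem 5.4]{AM} and \cite[Theorem 1]{S1} have the form
$$
\frac12\sum_{j=0}^{n-1}\arcsin\frac{\pi(x_{j+1}-x_j)}{1-2x_j},\qquad 0=x_0\le x_1\le\dots\le x_n=x.
$$
For $x>0$ every such sum exceeds $\pi x/2$. So \eqref{mainT} is strictly stronger than both estimates for all $V\ne0$, even in the least favorable case $D=d$.
\end{remark}

\begin{remark}
Theorem \ref{Tsharp} establishes optimality in terms of $v$, $d$, and $D$. We do not claim optimality for each individual pair $\sigma,\Sigma$, nor that \eqref{finite} is best possible for a given $N$. For instance, for $N=2$ the Davis--Kahan bound $M(v,d,\infty)$ holds whatever the step. We have not been able to decide whether $D$ can be replaced in \eqref{mainT} by $\frac12\inf_k(\lambda_{k+2}-\lambda_k)$, which would include that case.
\end{remark}

We close the section with the a posteriori form of the main result.

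\begin{theorem}
Let $A$ be self-adjoint, $V$ bounded and self-adjoint, and $L=A+V$. Suppose that $\spec(L)$ is the union of non-empty sets $\omega$ and $\Omega$ with $\dist(\omega,\Omega)=\delta>2\|V\|$. Let $\Delta$ be the step of a separating sequence for this partition, and put $\sigma=\spec(A)\cap\cO_{\|V\|}(\omega)$. Then
$$
\arcsin\|\sE_A(\sigma)-\sE_L(\omega)\|\le M(\|V\|,\delta,\Delta),
$$
and this bound is optimal.
\end{theorem}

\begin{proof}
Apply Theorems \ref{Tmain} and \ref{Tsharp} to the operator $L$ and the perturbation $-V$.
\end{proof}

\section{Blocks of levels of the quantum harmonic oscillator}\label{Sosc}

Let $A=\frac12(-\nabla^2+|x|^2)$ be the oscillator Hamiltonian in $L_2(\R^\nu)$. Its spectrum consists of the eigenvalues $n+\nu/2$, $n=0,1,2,\dots$. Fix an integer $m\ge1$, group the levels into consecutive blocks of $m$, and select every second block:
$$
\sigma=\{n+\nu/2\mid\lfloor n/m\rfloor\text{ is even}\},\qquad\Sigma=\spec(A)\setminus\sigma.
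$$
Here $d=1$ and $D=m$. The case $m=1$, where $\Ran P$ consists of the even functions, is the example of \cite[Section 6]{AM}. A bound in terms of $\|V\|/d$ alone cannot distinguish between different $m$, whereas \eqref{main} is exact for each of them.

\begin{proposition}
For this operator and this partition, and for $0\le v<1/2$,
$$
\sup_{V=V^*,\ \|V\|\le v}\theta=\frac12\arcsin\left(\frac{\sin(\pi v/m)}{\sin(\pi/(2m))}\right).
$$
\end{proposition}

\begin{proof}
The upper bound follows from Theorem \ref{Tmain}. For the lower one, let $A^\circ$ and $V^\circ$ be the operators from the proof of Theorem \ref{Tsharp} with $d=1$ and $D=m$. The eigenvalues $2mj\pm\frac12$, $j\in\Z$, of $A^\circ$ are simple. For an integer $r\ge1$, let $E_r$ project onto the span of the eigenvectors with $|j|<r$. Let $\theta_r$ be the maximal angle \eqref{theta} for $A^\circ$ and the perturbation $E_rV^\circ E_r$. These perturbations have norm at most $v$ and converge strongly to $V^\circ$. By Lemma \ref{Llim}, $\liminf_r\theta_r\ge M(v,1,m)$.

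For $|j|<r$, the shift by $2mr+(\nu-1)/2$ takes $2mj+\frac12$ into $\sigma$ and $2mj-\frac12$ into $\Sigma$. After this shift, the part of $A^\circ$ in $\Ran E_r$ is therefore unitarily equivalent to the part of $A$ in a finite-dimensional reducing subspace, and the two partitions match. Transfer $E_rV^\circ E_r$ to that subspace and extend it by zero. This gives a perturbation of $A$ of norm at most $v$ whose maximal angle is $\theta_r$.
\end{proof}

\end{document}
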